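# Tilings, Gibbs Measures, and Rigid Interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a translation-invariant finite-range interaction on $\mathbb Z^2$, with finitely many spin values, that has exactly two ergodic Gibbs measures, both extremal. It has a further Gibbs measure in which these two phases are separated by a rigid straight interface. Thus the Aizenman–Higuchi theorem does not extend to general finite-range planar models, even when the phases break no translation symmetry. The proof renormalizes a self-simulating tile set with movable parts at every scale.

**Keywords:** Gibbs measure, Dobrushin state, Wang tiles, renormalization

## 1 Introduction

A Gibbs measure is an equilibrium state of an infinite system of locally interacting spins. When a system has two phases, one can try to impose one of them on the upper half of space and the other on the lower half. For the three-dimensional Ising model at low temperature, Dobrushin [4] showed that this produces a new Gibbs measure, in which the interface stays at a fixed height. In the plane, the interface fluctuates without bound [8]. Aizenman [1] and Higuchi [11] proved that every Gibbs measure of the planar Ising model is a mixture of the two phases, and the analogous result holds for noncritical Potts models [2]. Dobrushin and Shlosman [5] excluded planar interfaces at low temperature for models with finitely many periodic ground states that satisfy the Peierls condition. The common expectation has been that no planar finite-range model has a rigid interface.

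In this article, we show that such an interface can exist, and that it can separate two translation-invariant pure phases. The closest earlier work known to us is the reliable one-dimensional automaton of Gács [7], whose space-time diagrams can be read as non-periodic planar Gibbs measures. There the bulk itself carries a rigid hierarchical grid. In our model the corresponding grid floats, so that the two phases have trivial tail, and yet the interface does not move.

We use several known ideas. Self-simulating tile sets that tolerate holes are due to Durand, Romashchenko and Shen [6], and the removal of errors in islands comes from [7,6]. Our random displacements resemble Ornstein's random spacers [12]. Tuning finitely many fields along a renormalization flow is in the spirit of [9], and the argument for translation invariance follows the pattern of [13].

## 2 Preliminary Definitions

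### 2.1 Patterns and Gibbs Measures

Let $A$ be a finite alphabet. A *configuration* is an element of $A^{\mathbb Z^2}$. Distances are taken in the maximum norm, and $B(v,r)$ is the closed ball. For a function $f$ of configurations, $f(\sigma,v)$ denotes its value on the translate of $\sigma$ that brings $v$ to the origin. We write $\operatorname{var}_r f$ for the supremum of $|f(\sigma)-f(\sigma')|$ over pairs that agree on $B(0,r)$. If it vanishes, $f$ has *range* $r$.

A *potential* is a formal sum $\Phi(\sigma)=\sum_v f(\sigma,v)$, abbreviated $\sum f$, where $\operatorname{var}_r f$ decays exponentially. The difference $\Phi(\sigma')-\Phi(\sigma)$ is defined whenever $\sigma$ and $\sigma'$ differ at finitely many sites, and we identify potentials with the same differences. If $f$ has finite range, $\Phi$ is a *finite-range interaction*. It equals minus the Hamiltonian, with the temperature absorbed.

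A probability measure on a closed set $X$ is *Gibbs for $\Phi$ on $X$* if, given the configuration outside any finite set, its completions in $X$ have probabilities proportional to $e^{\Phi}$. The default is $X=A^{\mathbb Z^2}$. In that case every Gibbs measure is a unique mixture of extremal ones, distinct extremal Gibbs measures are mutually singular, and the ergodic components of a translation-invariant Gibbs measure are Gibbs [10, Chapters 7 and 14].

A *Wang tile* is a unit square with colored sides. A pattern of Wang tiles is *valid* if adjacent tiles have the same color on their common side.

### 2.2 Comparing Random Fields

We need Dobrushin's comparison argument [3] in the following form.

**Lemma 1.** *Let $\omega,\omega'$ be finite-valued random fields on $\mathbb Z^2$. Suppose that their conditional laws at $v$, given all other coordinates, are within total variation distance $b_v+\sum_{w\ne v}C_{vw}\mathbf 1[\omega_w\ne\omega'_w]$. Then there is a coupling for which $q_v=\Pr(\omega_v\ne\omega'_v)$ satisfies $q_v\le b_v+\sum_wC_{vw}q_w$ for all $v$.*

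*Proof.* By compactness, some coupling minimizes $\sum_v2^{-|v|}q_v$. If the inequality failed at $v$, resampling both fields at $v$ with an optimal coupling would decrease $q_v$ and preserve the other terms. ∎

## 3 A Tile Set with Movable Squares

Our main result is the following.

**Theorem 1.** *There are a finite alphabet $A$, a finite-range function $s:A^{\mathbb Z^2}\to\{-,0,+\}$ and an integer $p$ such that, for every $\varepsilon>0$, some finite-range interaction on $A^{\mathbb Z^2}$ has the following properties.*

1. *It has exactly two ergodic translation-invariant Gibbs measures $\mu^+$ and $\mu^-$, and both are extremal.*
2. *It has a Gibbs measure $\nu$, invariant under horizontal translations, such that for all $v=(v_1,v_2)$,*
$$\nu(s(\sigma,v)=+)\ge1-\varepsilon\ \text{ if } v_2\ge0,\qquad \nu(s(\sigma,v)=-)\ge1-\varepsilon\ \text{ if } v_2\le-p .$$
*As $n\to\infty$, the average of $\nu$ seen from the heights $1,\dots,n$ tends to $\mu^+$, and its average seen from the heights $-n,\dots,-1$ tends to $\mu^-$.*

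The model penalizes violations of a hierarchical tiling rule. In a block of any level, a central square may be displaced by one lattice unit. A typical point lies in infinitely many such squares, and this restores translation invariance. The interface runs along the boundaries of blocks of all levels, so it is never displaced.

Throughout, $p=10^6$ and $D=10^8$. The integer $N$ is a multiple of $8$ that is much larger than $D$, and $\ell_k=pN^k$. The parameter $\beta$ is chosen last, and is large. The letter $C$ denotes constants that may depend on $N$, but not on $k$ or $\beta$.

### 3.1 Tiles and Blocks

A *label* consists of a *spin* in $\{+,-\}$ and, for each side of a tile, a *jump* in $\{0,\pm e_1,\pm e_2\}$. A rectangular array of labels is *closed* if neighbors have the same jump on their common side, and there is a function $\xi$ with values in $\mathbb Z^2$ such that the jump between $z$ and $z+e_i$ is $\xi(z+e_i)-\xi(z)$. This is a condition on $2\times2$ subarrays. Let $Q$ be the central square of side $N/4$ in an $N\times N$ square.

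**Lemma 2.** *For all large $N$ there are a finite set $T$ of labeled Wang tiles and distinct valid $N\times N$ patterns $S_u(t)$, for $t\in T$ and $u\in\{0,e_1,e_2\}$, with the following properties.*

*(a) Valid rectangular patterns have closed labels. All tiles of $S_u(t)$ have the spin of $t$. Each outer side of $S_u(t)$ carries the corresponding jump of $t$, and the inner jumps are those of $\xi=u\mathbf 1_Q$. The patterns $S_u(t)$ and $S_0(t)$ differ only within distance $30$ of the boundary of $Q$.*

*(b) The patterns $S_u(t)$ and $S_{u'}(t')$ match along a side if and only if $t$ and $t'$ do. In a valid rectangular pattern, their occurrences lie on one grid of mesh $N$, and cover all cells at distance at least $2N$ from the boundary.*

*(c) Every valid pattern on $[-71,71]^2\setminus[-20,20]^2$ has a unique valid extension to $[-71,71]^2$.*

*(d) For some cell $z^*$ at distance more than $D$ from the boundary, the restriction of $S_0(t)$ to $B(z^*,D)$ depends only on the label of $t$. There are tiles $t^+,t^-$, with zero jumps and the indicated spins, such that $t^+$ can be placed directly above $t^-$.*

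*Proof.* We adapt the fixed-point construction of [6]. Given a program $\pi$ for a universal Turing machine, we first define an auxiliary set of *cells*. A cell carries an address in $(\mathbb Z/N)^2$. Addresses increase by $e_i$ in direction $e_i$, and so divide the plane into $N\times N$ macro-tiles. A cell also carries a label $d$, required to be constant on each macro-tile. The cells adjacent to the boundary of $Q$ carry a common vector $u$. The *own label* of a cell is computed from its address, $d$ and $u$ as prescribed in (a), with $d$ in the role of the label of $t$. We require the own labels to be closed.

Finally, a cell carries a tile from a fixed set of blanks, wire pieces and tiles for space-time diagrams of the machine. Its role is prescribed by its address. From the middle of each side of a macro-tile, $\lceil\log^2N\rceil$ wires carry a bit string to a computation zone of side $N/8$. Within distance $30$ of the boundary there are only blanks and straight wires. In the zone, the machine runs $\pi$ on the input consisting of $\pi$, $N$, $d$ and the four strings, and it must accept. All these rules concern $2\times2$ patterns. With any simple routing of the wires, they can be checked in time polynomial in $|\pi|+\log N$.

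Let $T(\pi,N)$ be the set of $51\times51$ patterns of cells that obey the rules. Such a *window* is a Wang tile whose colors are its overlaps with the four neighboring windows. Its label is the own label of its central cell. Valid rectangular patterns of windows correspond to patterns of cells that obey the rules.

Colors have $O(\log N)$ bits. Let $\pi$ be the program that accepts $(\pi',N,d,c_1,\dots,c_4)$ exactly when the $c_i$ encode the colors of a tile of $T(\pi',N)$ with label $d$. It runs in time polynomial in its input length, so for large $N$ the computation fits in the zone. Put $T=T(\pi,N)$. The macro-tiles then correspond bijectively to the pairs $(t,u)$.

Surround the macro-tile of $(t,u)$ by a border of width $25$, continuing the wires and reading the neighboring labels $d$ from the window $t$. The result obeys the rules. Let $S_u(t)$ be its array of windows. Then (a) holds. Matching tiles give consistent borders, and matching patterns carry equal strings on their common side, which proves the first claim of (b). In a valid pattern the addresses determine the grid, and every macro-tile whose eight neighbors are complete has the prescribed border. This proves the rest of (b).

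For (c), consider a cell within distance $25$ of the hole. The positions whose windows contain it form a $51\times51$ square. The part of this square outside the hole is nonempty and connected, so all given windows agree on the cell. Every $2\times2$ group of such cells also lies in a given window. Hence these cells obey the rules and determine the missing tiles.

For (d), choose $z^*$ far from the wires, the zone and the boundary. For $t^\pm$, take windows of blank cells on the two sides of a horizontal macro-tile boundary, with suitable labels. ∎

A *level-$0$ block* of type $t$ is the tile $t$. A *level-$(k+1)$ block* of type $t$ is obtained by choosing $u$ and replacing every tile of $S_u(t)$ by a level-$k$ block of that type. A block is *canonical* if all choices made in it are $u=0$. By iterating (b), the level-$k$ blocks in a valid rectangle cover all cells at distance at least $3N^k$ from the boundary, and there they lie on a unique grid.

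### 3.2 Layouts and Defects

Let $A=T\cup\{\text{blank}\}$, and call the non-blank sites *nodes*. The *layout* of a valid rectangular pattern places the tile at $z$ on the site $pz+\xi(z)$ and leaves the other enclosed sites blank. It is defined up to translation.

The boundary nodes of a level-$k$ block form an exact square frame, which encloses its other nodes. Its lower left node is its *anchor*. The anchors of adjacent blocks differ by $\ell_ke_i$ plus a jump. We let $s(\sigma,v)$ be the spin of the node nearest to $v$, or $0$ if there is no node within distance $p$. Here and below, ties are broken by a fixed rule that commutes with translations.

A site $v$ is a *defect* of $\sigma$ unless $\sigma$ agrees on $B(v,3p)$ with the layout of a valid $11\times11$ pattern whose central node is within distance $p$ of $v$.

**Lemma 3.** *If $R\ge10\ell_k$ and $\sigma$ has no defects in $B(v,R)$, then $\sigma$ agrees on $B(v,R/2)$ with the layout of a valid array of level-$k$ blocks.*

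*Proof.* Every node in $B(v,R)$ has four matching neighbors, at the positions given by its jumps. The moves to the east and north neighbors are invertible and commute. Starting from a node near $v$, they define a valid square pattern, whose tile $z$ lies within $2|z|$ of the position $pz$ relative to the starting node. Its layout covers $B(v,0.98R-2p)$. It agrees with $\sigma$ there, because each site of this ball is within distance $p$ of one of its nodes, and that node is not a defect. Now divide the pattern into blocks. ∎

A level-$k$ block occurring in $\sigma$ is *clear* if there is no defect within distance $10\ell_k$ of its anchor. By Lemma 3, distinct clear blocks of the same level are disjoint.

**Lemma 4.** *Suppose that all defects of $\sigma$ in $B(v,100\ell_k)$ lie in $B(v,\ell_k)$. Then $\sigma$ can be changed inside $B(v,25\ell_k)$ so that these defects disappear, no others appear, and all level-$k$ blocks meeting $B(v,19\ell_k)$ are canonical.*

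*If two configurations have no defects in $B(v,100\ell_k)$, agree outside $B(v,15\ell_k)$, and have only canonical clear blocks of level $k$, then they are equal.*

*Proof.* By Lemma 3, the annulus between the radii $15\ell_k$ and $80\ell_k$ is filled with clear level-$k$ blocks. Any two are joined by a chain of at most $10^3$ adjacent blocks. Their anchors therefore lie within $10^3$ of one translate of $\ell_k\mathbb Z^2$. Since $\ell_k\ge10^6$, this indexes the blocks consistently by points of $\mathbb Z^2$, where we give the index $0$ to the lattice point nearest to $v$.

The types form a valid pattern on $[-71,71]^2\setminus[-20,20]^2$. Fill the hole by Lemma 2(c), using canonical blocks. The layout of the completed array agrees with $\sigma$ on the surrounding blocks, since jumps determine relative positions. This gives the required change. The second claim follows from the uniqueness in Lemma 2(c). ∎

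We call this operation the *level-$k$ repair* at $v$.

## 4 Cleaning and Renormalization

### 4.1 Cleaning

A *$k$-island* is a nonempty set of defects that has diameter at most $\ell_k$ and is at distance more than $\ell_{k+1}/8$ from all other defects. Its *anchor* is its lexicographically least site. Let $\Omega_k$ be the set of configurations that have no $j$-islands for $j<k$, and whose clear blocks of level at most $k$ are canonical. Thus $\Omega_0=A^{\mathbb Z^2}$.

**Lemma 5.** *(a) If $\sigma\in\Omega_k$ and $j\le k$, then every defect has at least $2^j$ defects within distance $\ell_j/4$.*

*(b) Let $Y$ be a union of $n$ squares of the $\ell_k$-grid. The configurations of $\Omega_k$ with $m$ defects within distance $30\ell_k$ of $Y$ have at most $e^{Cm+C(k+1)n}$ restrictions to $Y$.*

*Proof.* (a) Let $v$ be a defect and $j<k$. The defects in $B(v,\ell_j/2)$ do not form a $j$-island, so some defect $w$ satisfies $\ell_j/2<|v-w|\le\ell_j/2+\ell_{j+1}/8$. The balls of radius $\ell_j/4$ around $v$ and $w$ are disjoint and lie in $B(v,\ell_{j+1}/4)$. The claim follows by induction on $j$.

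(b) Call a square of the $\ell_j$-grid *dirty* if there is a defect within distance $20\ell_j$ of it. By (a), $Y$ contains at most $Cm2^{-j}$ dirty squares of side $\ell_j$. The content of any other such square is determined by an offset and the types of a bounded number of canonical level-$j$ blocks, that is, by $C(j+1)$ bits.

Describe the pattern from the top down. For each square, record whether it is dirty. If it is not, or if $j=0$, record its content, and otherwise pass to its $N^2$ subsquares. The description has at most $C(k+1)n+C\sum_j(j+1)2^{-j}m$ bits. ∎

We pass from $\Omega_k$ to $\Omega_{k+1}$ in two *half-steps*.

The first half-step performs a level-$k$ repair at the anchor of every $k$-island. These repairs are far apart. They delete the $k$-islands and create no $j$-islands for $j\le k$. Every block of level at most $k$ that is new or becomes clear lies in a refilled region, and so is canonical. The result therefore lies in the set $\Omega'_k$ of configurations in $\Omega_k$ without $k$-islands.

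In a configuration of $\Omega'_k$, every clear level-$(k+1)$ block is a pattern $S_u(t)$ of canonical level-$k$ blocks. The second half-step replaces $u$ by $0$ in all of them. This preserves the defects, and the result lies in $\Omega_{k+1}$.

Let $c_k:\Omega_0\to\Omega_k$ be the composite map, and write $\sigma_k=c_k(\sigma)$. It commutes with translations, has range at most $14\ell_k$, and fixes $\Omega_k$ pointwise.

We now describe the fibers of a half-step $c:\Omega\to\Omega'$. An *excitation* $\gamma$ of $\tau\in\Omega$ at $v$ is a pattern that may be written into $\tau$, giving $\tau^\gamma\in\Omega$, of the following kind.

- In the first half-step, $\gamma$ is a pattern on $B(v,25\ell_k)$ such that $\tau^\gamma$ has a $k$-island anchored at $v$ whose repair gives back $\tau$.
- In the second, $\gamma$ changes $u=0$ to $e_1$ or $e_2$ in a clear level-$(k+1)$ block anchored at $v$.

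In both cases $\gamma$ is supported in $B(v,\ell_{k+1})$, and the set of excitations depends only on $\tau$ in $B(v,12\ell_{k+1})$.

The fiber $c^{-1}(\sigma)$ consists exactly of the configurations $\sigma^\omega$, where each $\omega_v$ is either empty or an excitation of $\sigma$ at $v$. In the first half-step, the islands are also required to be more than $\ell_{k+1}/8$ apart. The family $\omega$ is determined by $\sigma^\omega$. Given its other coordinates, the allowed nonempty values of $\omega_v$ are the excitations at $v$ of $\sigma^{\omega\setminus v}$.

### 4.2 The Renormalized Potentials

Let $\mathcal P$ be the finite set of valid patterns on $[-D,D]^2$. A *level-$k$ collar* of type $P\in\mathcal P$ is an occurrence of the layout of the array of canonical level-$k$ blocks with types $P$. Its anchor is that of its central block. Its *territory* consists of the sites whose nearest node belongs to the central block. Territories of distinct level-$k$ collars are disjoint. For $h\in\mathbb R^{\mathcal P}$, let $[h]_k$ be the finite-range potential that gives each collar of type $P$ the value $h(P)$.

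By Lemma 3, in a configuration of $\Omega_k$ every site outside the territories is within $5D\ell_k$ of a defect. Hence every function $\varphi$ of range $D\ell_k/2$ satisfies, on $\Omega_k$,
$$\textstyle\sum\varphi=[\hat\varphi]_k+\sum g. \tag{1}$$
Here $\hat\varphi(P)$ is the sum of $\varphi$ over the territory of a collar of type $P$. The function $g$ equals $\varphi$ outside the territories and vanishes on them.

Put $m_k=\beta2^k/8$. A function $f$ is *$\alpha$-small* at level $k$ if
$$|f|\le e^{-\alpha m_k},\qquad \operatorname{var}_rf\le e^{-\alpha m_kr/\ell_{k+1}}\quad(r\ge0).$$
We only use $\alpha\ge10^{-7}$. For large $\beta$, factors such as $C\ell_{k+1}^2$ are smaller than any prescribed positive power of $e^{m_k}$, uniformly in $k$. Likewise, a sum of three $\alpha$-small functions is $\alpha/2$-small.

**Definition 1.** A potential on $\Omega_k$ is *admissible* if it has the form
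$$\textstyle\Phi_k=-\beta\,\#\{\text{defects}\}+\sum_{j=1}^k\sum g_j+[h_k]_k+\sum f_k,$$
where $\|h_k\|_\infty\le1$ and $f_k$ is $1$-small. Each $g_j$ has range $2D\ell_j$ and vanishes unless there is a defect within distance $5D\ell_j$. The sum of $|g_j|$ over any square of side $\ell_j$ is at most a constant $C_0$ depending only on $N$.

Fix $k$, and write $\ell=\ell_{k+1}$ and $m=m_k$. Consider a half-step $c:\Omega\to\Omega'$ and a potential $\Phi$ on $\Omega$ of the above form, except that its last term $f$ is only assumed to be $\alpha$-small.

The *activity* of an excitation is $z(\gamma,\tau)=e^{\Phi(\tau^\gamma)-\Phi(\tau)}$. We also define a *reference activity* $z_0$. In the first half-step it is $0$. In the second it is the activity computed from $[h_k]_k$ alone. Only collars near the boundary of $Q$ change their type, so this depends only on $u$ and the type of the block. In both cases, the sum $Z_0(\sigma,v)$ of the reference activities at $v$ is at most $C$, and depends only on $\sigma=c(\tau)$ in $B(v,12\ell)$.

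**Lemma 6.** *At every site, $\sum_\gamma|z-z_0|\le e^{-\alpha m/2}$, and in the first half-step $\sum_\gamma z\le e^{-2m}$. If $\tau$ and $\tau'$ agree on $B(v,r)$ with $r\ge99\ell$, then the activities at $v$ satisfy*
$$\textstyle\sum_\gamma|z(\gamma,\tau)-z(\gamma,\tau')|\le e^{-\alpha mr/5\ell}.$$

*Proof.* Any excitation changes $\sum f$ by at most $C\ell^2e^{-\alpha m}$.

In the first half-step, suppose that the island has $n$ defects. Then $n\ge2^k$. The term $[h_k]_k$ changes by at most $C$. The functions $g_j$ vanish near $v$ on $\tau$, and by Lemma 5(a) they contribute at most $Cn2^{-j}$ on $\tau^\gamma$. Thus $z\le e^{-\beta n/2}$. By Lemma 5(b) there are at most $e^{Cn}$ such excitations, so $\sum z\le e^{-\beta2^k/4}=e^{-2m}$.

In the second half-step, the defects and the terms $g_j$ do not change. Hence $|\log(z/z_0)|\le C\ell^2e^{-\alpha m}$, which gives the first claim.

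For the last claim, the excitations and the changes of all finite-range terms are the same for $\tau$ and $\tau'$. Let $w$ be at distance $d$ from $v$. Pairing the four terms in either of two ways gives
$$|f(\tau^\gamma,w)-f(\tau,w)-f(\tau'^\gamma,w)+f(\tau',w)|\le2e^{-\alpha m\max(r-d,\;d-2\ell)/\ell}.$$
The maximum is at least $r/4+d/3$. Sum over $w$, and use that the total activity is at most $C$. ∎

**Lemma 7.** *There are a probability kernel $\Pi$ from $\Omega'$ to the fibers of $c$, commuting with translations, and an $(\alpha/1200)$-small function $f'$, with the following properties.*

*(a) Put $\Phi'=\Phi+\sum\log(1+Z_0)+\sum f'$. If $X\subset\Omega'$ is closed and $\mu$ is Gibbs for $\Phi$ on $c^{-1}(X)$, then $c\mu$ is Gibbs for $\Phi'$ on $X$, and $\mu=(c\mu)\Pi$.*

*(b) Under $\Pi(\sigma,\cdot)$, given the other coordinates, $\omega_v$ is empty with weight $1$ and equals $\gamma$ with weight $z(\gamma,\sigma^{\omega\setminus v})$.*

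*(c) Any two laws $\Pi(\sigma,\cdot)$ and $\Pi(\sigma',\cdot)$ have a coupling such that $\Pr(\omega_v\ne\omega'_v)\le e^{-\alpha md/1200\ell}$ whenever the distance $d$ from $v$ to $\{\sigma\ne\sigma'\}$ is at least $300\ell$.*

*Proof.* For $t\in(0,1]$, multiply every activity by $t$. Random families with the resulting conditional laws exist as limits of finite-volume ones. Compare two such families over $\sigma$ and $\sigma'$, and let $d_v$ be the distance from $v$ to $\{\sigma\ne\sigma'\}$.

The two conditional laws at $v$ are within total variation distance $t\sum_\gamma|z-z'|$. This is always at most $Ct$. If $d_v>100\ell$, the reference activities agree. The two bounds of Lemma 6 then give the bound $te^{-\alpha m(1+r/\ell)/300}$, where $r$ is the distance from $v$ to the nearest difference between $\sigma^{\omega\setminus v}$ and $\sigma'^{\,\omega'\setminus v}$. Hence Lemma 1 applies with
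$$b_v=Ct\,e^{-\alpha m(d_v-100\ell)/600\ell},\qquad C_{vw}=t\,e^{-\alpha m\max(1,\,|v-w|/\ell)/300}.$$
For large $\beta$ we have $\sum_wC_{vw}e^{\alpha m|v-w|/600\ell}\le1/2$. Iterating the inequality of Lemma 1 gives $q_v\le2b_v$, so
$$q_v\le t\,e^{-\alpha md_v/1200\ell}\qquad\text{if }d_v\ge300\ell. \tag{2}$$
The same argument applies when the families are frozen outside a finite set. It also shows that the effect of the frozen values decays in the same way with their distance from $v$.

In particular, the infinite-volume law $P_{t,\sigma}$ is unique. Put $\Pi(\sigma,\cdot)=P_{1,\sigma}$, which gives (b) and (c). Define
$$f'(\sigma,v)=\int_0^1P_{t,\sigma}(\omega_v\ne\emptyset)\,\frac{dt}t-\log(1+Z_0(\sigma,v)).$$
By Lemma 6, the probability in the integral is within $te^{-\alpha m/2}$ of $tZ_0/(1+tZ_0)$. Thus $|f'|\le e^{-\alpha m/2}$. Together with (2), this shows that $f'$ is $(\alpha/1200)$-small.

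It remains to prove (a). Changing one coordinate $\omega_v$ is a finite modification within a fiber. So the conditional law of $\mu$ on a fiber satisfies (b), and equals $\Pi$ by uniqueness.

Let $Y$ be finite and let $Y'$ be a much larger square. Condition on $\sigma$ outside $Y$ and on the restriction $\omega^{\mathrm{out}}$ of $\omega$ to the complement of $Y'$. Each completion $\sigma\in X$ then has weight $e^{\Phi(\sigma^{\omega^{\mathrm{out}}})}\Xi(\sigma)$, where $\Xi$ is the partition function of the excitations anchored in $Y'$. Differentiating in $t$ gives
$$\log\Xi(\sigma)=\sum_{v\in Y'}\int_0^1P_{t,\sigma}(\omega_v\ne\emptyset\mid\omega^{\mathrm{out}})\,\frac{dt}t .$$
Subtract these expressions for two completions. By the frozen version of (2), the differences of the summands have a summable bound. Each summand converges as $Y'$ grows, uniformly in $\omega^{\mathrm{out}}$. The logarithm of the ratio of the two weights therefore converges uniformly to the difference of $\Phi'$. ∎

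### 4.3 Tuning the Fields

For $P\in\mathcal P$, apply $S_u$ to its central tile and $S_0$ to the others. For a cell $z$ of the central $N\times N$ square, let $P_{u,z}\in\mathcal P$ be the resulting pattern around $z$. Define
$$\mathcal R(h)(P)=\log\sum_u\exp\sum_zh(P_{u,z}).$$

**Lemma 8.** *Applied to an admissible $\Phi_k$, the two half-steps produce a potential $\Phi_{k+1}$ on $\Omega_{k+1}$ with*
$$h_{k+1}=\mathcal R(h_k)+y_k,\qquad\|y_k\|_\infty\le C\ell_{k+1}^2e^{-10^{-7}m_k}.$$
*It satisfies all conditions of admissibility except possibly the bound on $h_{k+1}$.*

*Proof.* Apply Lemma 7 with $\alpha=1$ and then with $\alpha=1/2400$. The sum $F$ of $f_k$ and the two new functions is $10^{-7}$-small at level $k$. Let $F'$ be a truncation of $F$ to range $D\ell_{k+1}/2$, obtained by fixing an extension in $\Omega_{k+1}$ of each pattern of that radius. Then $f_{k+1}=F-F'$ is bounded by $e^{-5m_k}$, and beyond that range it has the same variations as $F$. Since $N\ge D$, it is $1$-small at level $k+1$.

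Now apply (1) at level $k+1$ to $[h_k]_k+\sum\log(1+Z_0)+\sum F'$. This defines $g_{k+1}$, with a bound $C_0$ that depends only on $N$. The first two terms together contribute exactly $\mathcal R(h_k)$ to the new field, and the third contributes $y_k$. ∎

**Lemma 9.** *For all large $\beta$ there is $h_0$ such that the finite-range interaction*
$$\Phi_0=-\beta\,\#\{\text{defects}\}+[h_0]_0$$
*generates admissible potentials $\Phi_k$ for all $k$, and $h_k$ converges to a constant vector.*

*Proof.* The constant vector $h^*=-\log3/(N^2-1)$ is fixed by $\mathcal R$. Write $\mathcal R(h^*+x)=h^*+Mx+E(x)$, where $M$ is linear and $E(x)=O(\|x\|^2)$. Choose $\theta\in(0,1)$ smaller than the modulus of every nonzero eigenvalue of $M$.

For any sequence with $\|a_k\|\le\theta^k$, the recursion $x_{k+1}=Mx_k+a_k$ has a solution with $\|x_k\|\le C\theta^k$. On the generalized kernel of $M$ take $x_k=\sum_{j<k}M^{k-1-j}a_j$, and on the complementary invariant subspace take $x_k=-\sum_{j\ge k}M^{k-1-j}a_j$.

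Let $\mathcal K$ be the compact convex set of sequences with $\|x_k\|\le\eta\theta^k$, for a small $\eta$. Given $x\in\mathcal K$, apply Lemma 8 repeatedly, but overwrite the field at each level $k$ by $h^*+x_k$. All the resulting potentials are admissible, so this defines vectors $y_k(x)$. Each depends continuously on $x_0,\dots,x_k$, because the functions in Lemma 7 are uniform limits of finite-volume expressions.

Map $x$ to the solution above for $a_k=E(x_k)+y_k(x)$. If $\eta$ is small and then $\beta$ is large, this is a map from $\mathcal K$ to itself, continuous in the product topology. By the Schauder–Tychonoff theorem it has a fixed point. At that point the overwriting changes nothing. ∎

We fix this interaction from now on. Let $\Pi_k$ be the composite kernel from $\Omega_k$ to $\Omega_0$. By Lemma 7, under every Gibbs measure the law of $\sigma_k$ is Gibbs for $\Phi_k$ on $\Omega_k$, and the conditional law of $\sigma$ given $\sigma_k$ is $\Pi_k$. Lemmas 6, 7(b) and 9 give the following.

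**(∗)** Given $\sigma_{k+1}$, a specified site is the anchor of a $k$-island of $\sigma_k$ with probability at most $e^{-2m_k}$. The vector $u$ chosen in a specified clear level-$(k+1)$ block has a law within $o(1)$ of the uniform one as $k\to\infty$.

**Lemma 10.** *If $\tau,\tau'\in\Omega_k$ agree on $B(0,1000\ell_k)$, then the marginals of $\Pi_k(\tau,\cdot)$ and $\Pi_k(\tau',\cdot)$ on $B(0,\ell_k)$ are within total variation distance $o(1)$, uniformly as $k\to\infty$.*

*Proof.* Use the coupling of Lemma 7(c) in each half-step, for $j=k-1,\dots,0$. Each time, shrink the ball of agreement by $400\sqrt{\ell_{j+1}\ell_k}$. The total loss is less than $999\ell_k$. Since $m_j\sqrt{\ell_k/\ell_{j+1}}\ge m_{k-1}$, each half-step fails with probability at most $C\ell_k^2e^{-10^{-7}m_{k-1}}$. ∎

## 5 Two Phases and Their Interface

We first classify the invariant Gibbs measures, and then construct the interface.

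**Lemma 11.** *Let $\mu$ be a translation-invariant Gibbs measure. For every $a$, the probability that $\sigma_k$ has a defect in $B(0,a\ell_k)$ is at most $C_a(k+1)2^{-k}$.*

*Proof.* Fix $k$, and let $Y$ be a square of side $L\to\infty$. Given $\tau\in\Omega_k$, overwrite the part of $Y$ at distance more than $14\ell_k$ from its complement with a defect-free layout, and apply $c_k$. The result $\tau^*\in\Omega_k$ agrees with $\tau$ outside $Y$ and has $O(L)$ defects in $Y$.

If a completion $\tau'\in\Omega_k$ has $n$ defects in $Y$, then admissibility and Lemma 5(a) give
$$\Phi_k(\tau')-\Phi_k(\tau^*)\le-\beta n/2+CL^2/\ell_k^2+O(L).$$
By Lemma 5(b), there are at most $\exp(Cn+C(k+1)L^2/\ell_k^2+O(L))$ such completions. Hence $n\le C(k+1)L^2/\ell_k^2$ with probability tending to $1$. By invariance, the origin is a defect of $\sigma_k$ with probability at most $C(k+1)/\ell_k^2$.

A defect in $B(0,a\ell_k)$ forces $2^k$ defects in $B(0,(a+1)\ell_k)$. Markov's inequality finishes the proof. ∎

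**Lemma 12.** *Under a translation-invariant Gibbs measure, $s(\sigma_k,0)$ converges almost surely to a translation-invariant sign. For each sign there is at most one ergodic Gibbs measure with that limit.*

*Proof.* By Lemma 11 and the Borel–Cantelli lemma, almost surely $\sigma_k$ has no defect in $B(0,100\ell_{k+1})$ for all large $k$. Near the origin, the next step then only resets blocks, so $s(\sigma_{k+1},0)=s(\sigma_k,0)$. The probability that the origin is within $2p$ of the frame of a clear level-$k$ block tends to $0$. Thus the limit is the same at neighboring sites.

Let $\mu$ be ergodic with limit $+$. Let $\rho_k(P)$ be $\ell_k^2$ times the probability that $\sigma_k$ has a level-$k$ collar of type $P$ anchored at the origin. Territories have area $(1+o(1))\ell_k^2$, and they contain the origin with probability $1-o(1)$. So the mass of $\rho_k$ tends to $1$, and it concentrates on patterns with central spin $+$.

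Let $K$ be the Markov kernel on $\mathcal P$ that sends $P$ to $P_{u,z}$ for uniform $u$ and $z$. By (∗) and Lemma 11,
$$\rho_k=\rho_{k+1}K+o(1).$$
The kernel $K$ preserves the central spin. By Lemma 2(d), choosing $(u,z)=(0,z^*)$ twice leads to a pattern that depends only on that spin. This is Doeblin's condition, so on patterns with central spin $+$, the powers of $K$ converge to a single law $\rho^+$. Since $\rho_k=\rho_{k+n}K^n+o(1)$ for every $n$, we obtain $\rho_k\to\rho^+$.

Let $\varphi$ have finite range. By Lemma 10, $\Pi_k\varphi$ is uniformly within $o(1)$ of a function $\varphi_k$ of range $1000\ell_k$, which does not depend on $\mu$. By (1) and Lemma 11,
$$\int\varphi\,d\mu=\sum_P\rho^+(P)\,\hat\varphi_k(P)/\ell_k^2+o(1).$$
The sum does not depend on $\mu$, which proves uniqueness. The sign $-$ is handled in the same way. ∎

**Lemma 13.** *Every ergodic Gibbs measure $\mu$ is extremal.*

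*Proof.* Let $E_k$ be the event that, in $\sigma_{k+1}$, the origin is within $\ell_k$ of the center of a clear level-$(k+1)$ block. By Lemma 11 and invariance, $\mu(E_k)\ge N^{-2}$ for large $k$. By Fatou's lemma, a set of extremal components $\lambda$ of $\mu$ of positive measure satisfies $\delta:=\limsup_k\lambda(E_k)>0$.

Fix such a $\lambda$, and condition on a value of $\sigma_{k+1}$ in $E_k$. The ball $B(0,1001\ell_k)$ lies deep inside the movable square. By (∗), for each $u\in\{0,e_1,e_2\}$, with probability $1/3-o(1)$ the configuration $\sigma_k$ agrees on this ball with the translate of $\sigma_{k+1}$ by $u$.

By Lemma 10, on any fixed finite set, the marginals of $\lambda$ and of its translate by $-e_i$ therefore have a common part of mass at least $\delta/3$. So these two extremal Gibbs measures are not mutually singular, and hence they are equal. Thus $\lambda$ is translation-invariant.

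The average of any positive-measure set of such components is invariant and absolutely continuous with respect to $\mu$. By ergodicity, it equals $\mu$. Hence almost every such component equals $\mu$. ∎

*Proof of Theorem 1.* Place the canonical level-$n$ block of type $t^+$ above that of type $t^-$. Lay them out with the middle of their common side near the origin and the lowest row of the upper block at height $0$. Let $x$ be a limit point as $n\to\infty$. It has no defects and belongs to every $\Omega_n$. Its nodes have spin $+$ at heights at least $0$ and spin $-$ at heights at most $-p$, and no block crosses this line.

The set $c_n^{-1}(x)$ is nonempty and defined by finite-range constraints, so it carries a Gibbs measure $\nu_n$ for $\Phi_0$. By Lemma 7(a), $\nu_n=\Pi_n(x,\cdot)$. In particular, (∗) holds for $\nu_n$ at all levels below $n$.

Let $G_k(v)$ be the event that, for all $j$ with $k\le j<n$, no $j$-island of $\sigma_j$ is anchored in $B(v,\ell_{j+4})$. Then
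$$\nu_n(G_k(v))\ge1-\varepsilon_k,\qquad\varepsilon_k=C\sum_{j\ge k}\ell_{j+4}^2e^{-2m_j}. \tag{3}$$
Here $\varepsilon_k\to0$, and $\varepsilon_0\le\varepsilon$ for large $\beta$.

On $G_k(v)$, downward induction shows that $\sigma_k$ agrees on $B(v,\ell_{k+3})$ with a defect-free configuration obtained from $x$ by changing the choices $u$ inside its blocks. Every block keeps its nodes within its frame. Hence on $G_k(v)$,
$$s(\sigma_k,v)=+\ \text{ if }v_2\ge0,\qquad s(\sigma_k,v)=-\ \text{ if }v_2\le-p. \tag{4}$$

We claim that every limit point of $(\nu_n)$ is a Gibbs measure on $A^{\mathbb Z^2}$. Fix a finite set $Y$, let $n$ be large, and put $k=n-2$. Suppose that $\sigma\in G_k(0)$, and let $\sigma'$ be any modification of $\sigma$ on $Y$. For $j\ge k$, the configurations $\sigma_j$ and $\sigma'_j$ agree outside $B(0,15\ell_j)$.

In particular, all defects of $\sigma'_k$ in $B(0,\ell_{k+3})$ lie in $B(0,15\ell_k)$. Those that survive the next step, if any, form a $(k+1)$-island, and the following step removes them. Thus $\sigma'_n$ has no defects in $B(0,100\ell_n)$, and Lemma 4 gives $\sigma'_n=\sigma_n=x$.

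So with $\nu_n$-probability tending to $1$, the constraint $c_n(\sigma)=x$ excludes no completion on $Y$. Since $\Phi_0$ has finite range, the claim follows.

Take a limit point of $(\nu_n)$, and then a limit point $\nu$ of its horizontal averages. This is a horizontally invariant Gibbs measure. The events in (4) are local, so they have $\nu$-probability at least $1-\varepsilon_k$. The case $k=0$ gives the bounds in the theorem.

Any limit of the averages of $\nu$ seen from the heights $1,\dots,n$ is a translation-invariant Gibbs measure under which $s(\sigma_k,0)=+$ with probability at least $1-\varepsilon_k$. By Lemma 12, all its ergodic components equal one measure $\mu^+$. So $\mu^+$ exists and the averages converge to it. The same argument below the interface gives $\mu^-$. By Lemma 12 there are no other ergodic Gibbs measures, and by Lemma 13 these two are extremal. ∎

**Corollary 1.** *There is a finite-range interaction on $\mathbb Z^2$ whose periodic Gibbs measures are exactly the mixtures of two translation-invariant extremal ones, but which has infinitely many other extremal Gibbs measures.*

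*Proof.* Take $\varepsilon<1/2$ in Theorem 1. The average of the finitely many translates of a periodic Gibbs measure is a mixture of $\mu^+$ and $\mu^-$. By the uniqueness of the extremal decomposition, so is the measure itself. The measure $\nu$ is not such a mixture. It therefore has a non-periodic extremal component, which has infinitely many translates. ∎

The fields $h_0$ are tuned as a function of $\beta$, and we make no claim that Theorem 1 survives small changes of the interaction. We do not know whether its conclusion can hold on an open set of interactions.
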